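# Steady Ricci solitons without a critical point, and ancient Ricci flows out of polyhedra

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $n\ge4$ we construct complete steady gradient Ricci solitons on $\mathbb R^n$ with positive curvature operator whose potential has no critical point. They come from a general construction of ancient Ricci flows that stay within bounded distance of a prescribed moving convex polyhedron. The construction also gives steady solitons with any circumscribed pointed cone as asymptotic cone, eternal flows with bounded positive curvature operator that are not steady solitons, and ancient flows on spheres with any circumscribed convex body as blow-down.

## 1. Results

Throughout, $n=m+1\ge3$. The notation $\mathrm{Rm}>0$ or $\mathrm{Rm}\geq 0$ refers to the curvature operator.

### The critical point problem

A steady gradient soliton is a complete manifold with $\mathrm{Ric}=\nabla^2f$. It satisfies $\nabla R=-2\,\mathrm{Ric}(\nabla f)$, and $R+|\nabla f|^2$ is constant. So if $\mathrm{Ric}>0$, then $f$ has a critical point exactly when $R$ attains its maximum.

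The existence of such a point is a common hypothesis in the subject; see [H95, HS]. Whether it is automatic when $\sec\ge0$ and $\mathrm{Ric}>0$ is recorded as unknown in [DH, §4]. The best known results are affirmative:

- Lai [L2] proved that a critical point exists when $n=3$ and the curvature is positive.
- Fang [F] proved it when $n=4$, $\mathrm{Rm}>0$, and the soliton is $\kappa$-noncollapsed.

We show that the general answer is negative.

**Theorem A.** *For every $n\ge4$ there is a steady gradient soliton on $\mathbb R^n$ with $\mathrm{Rm}>0$ on which neither $f$ nor $R$ has a critical point.*

Thus Lai's theorem fails in every higher dimension, and noncollapsing cannot be dropped from Fang's.

### Three further results

The largest family of steady solitons with $\mathrm{Rm}\ge0$ known to us is the $(n-2)$-parameter family of Chan–Lai–Lee [CLL], which extends Lai's flying wings [L1].

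**Theorem B.** *Let $N$ be a set of unit vectors spanning $\mathbb R^m$, and suppose that some $V\in\mathbb R^m$ satisfies $\langle\nu,V\rangle=-2$ for all $\nu\in N$. Then there is a steady gradient soliton on $\mathbb R^n$ with $\mathrm{Rm}>0$ and asymptotic cone*
$$K_N=\{x:\langle x,\nu\rangle\le0\text{ for all }\nu\in N\}.$$
*For $n\ge4$ this gives pairwise non-homothetic solitons indexed by arbitrarily many real parameters, even among solitons with no critical point.*

Hamilton [H93b] proved that an eternal flow with bounded positive curvature operator is a steady soliton, provided $R$ attains its space-time supremum. The proviso is unnecessary in dimension two [DS, Chu], and for noncollapsed flows in dimension three [Br]. To our knowledge, no example showing its necessity was known.

**Theorem C.** *For every $n\ge3$ there is a complete Ricci flow on $\mathbb R^n$, defined for all $t\in\mathbb R$, with uniformly bounded positive curvature operator, whose time slices are not all isometric. In particular, it is not a steady soliton.*

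Bourni–Buttsworth–Lafuente–Langford [BBLL] constructed one $O(2)\times O(n-1)$-invariant ancient "pancake" on each $S^n$. The other positively curved ancient flows on spheres known to us, surveyed there, lie in finite-dimensional families.

**Theorem D.** *Let $P\subset\mathbb R^m$ be any bounded intersection of half-spaces $\{\langle x,\nu\rangle\le2\}$ with $|\nu|=1$. There is an ancient Ricci flow on $S^n$ with $\mathrm{Rm}>0$ such that $(S^n,t^{-2}g(t))\to P$ in the Gromov–Hausdorff sense as $t\to-\infty$.*

### The construction theorem

A *configuration* is a nonempty finite or countable family of pairs $(\nu_j,b_j)$, with $\nu_j\in S^{m-1}$ and $b_j\ge0$. Put
$$l_j(x)=2(\langle x,\nu_j\rangle-b_j),\qquad L=\sup_jl_j,\qquad P_t=\{x:L(x)+4t\le0\}.$$
Every face of $P_t$ moves inward with speed $2$, the speed of the cigar soliton $ds^2+\tanh^2\!s\,d\theta^2$.

The configuration is *admissible up to time* $T\in(-\infty,\infty]$ if there are $\Lambda,\Gamma\ge1$ such that, for all $x\in\mathbb R^m$ and $t<T$,
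$$\sum_j\frac1{\Lambda+L(x)-l_j(x)}\le\frac1{100},\tag{A1}$$
$$P_t\ne\emptyset\quad\text{and}\quad\operatorname{dist}(x,P_t)\le\Gamma\,(L(x)+4t)_+.\tag{A2}$$

**Theorem 1.1.** *For every configuration admissible up to time $T$ there are a constant $C=C(n,\Lambda,\Gamma)$, a complete $O(2)$-invariant Ricci flow $(M^n,g(t))_{t<T-C}$ with $\mathrm{Rm}\ge0$ and $R\le C$, and maps $X_t:M\to\mathbb R^m$, with the following properties.*

1. *The Hausdorff distance between $X_t(M)$ and $P_t$ is at most $C$, and*
$$|X_t(p)-X_t(p')|\le d_t(p,p')\le|X_t(p)-X_t(p')|+C.$$
2. *If the $\nu_j$ span $\mathbb R^m$, then $\mathrm{Rm}>0$. In this case $M$ is diffeomorphic to $S^n$ if the $P_t$ are bounded, and to $\mathbb R^n$ otherwise.*
3. *If $T=\infty$ and some $V$ satisfies $\langle\nu_j,V\rangle=-2$ for all $j$, then $\mathrm{Ric}=\nabla^2\langle X_t,V\rangle$.*

We do not claim uniqueness, or continuous dependence on the configuration.

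### Method and credit

The strategy is that of [BBLL]. Start from a thin circle bundle capped by cigars. Find preserved inequalities that are not covered by Hamilton's tensor maximum principle. Use them to obtain estimates independent of the age of the flow, and pass to a limit.

The inequalities of [BBLL] rely on cohomogeneity one. Here the only symmetry is $O(2)$, and we replace them by two inequalities for the radius of the circle (Lemmas 4.1 and 4.2). The other main ingredient is a soliton rigidity argument that needs no maximum of $R$ (§7).

Several ideas come from elsewhere:

- The polyhedral picture comes from Bourni–Langford–Tinaglia [BLT]. For mean curvature flow they treated regular polytopes and simplices, found non-translating eternal solutions, and showed that conical blow-downs force translation.
- Barriers built by mixing planar fronts are familiar in reaction–diffusion theory; see [GW].
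- Applying Perelman's curvature estimate after unwrapping a collapsed circle follows Lai [L2].
- The cancellation in Lemma 4.3 is of the kind used by Bamler–Zhang [BZ].
- Section 7 uses the steady version of Perelman's $\mathcal L$-length [P, §7], [Lo], in the spirit of the Cheeger–Gromoll splitting theorem.

## 2. Preliminaries

Write $\Box=\partial_t-\Delta$. Along a Ricci flow $\Box R=2|\mathrm{Ric}|^2$, and if $\Box v=0$ then
$$\Box|\nabla v|^2=-2|\nabla^2v|^2,\qquad\Box\Delta v=2\langle\mathrm{Ric},\nabla^2v\rangle,\qquad\Box|\nabla^2v|^2\le c_n|\mathrm{Rm}||\nabla^2v|^2.\tag{2.1}$$
If $\mathrm{Rm}\ge0$, then $g(t)$ is nonincreasing, $|\mathrm{Ric}|\le R$, and $|\mathrm{Rm}|\le c_nR$.

We use the following results of Hamilton for complete flows of bounded curvature.

- The condition $\mathrm{Rm}\ge0$ is preserved, and the rank of $\mathrm{Rm}$ is then nondecreasing in time. On an ancient flow with $\mathrm{Rm}\ge0$, for all sufficiently negative times, the image of $\mathrm{Rm}$ is parallel and independent of time. It is the restricted holonomy algebra, and the de Rham splitting of the universal cover is a splitting of flows [H86].
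- Uniform curvature bounds, together with a lower volume bound for unit balls, give smooth pointed subconvergence [H95, §16].
- On an ancient flow with $\mathrm{Rm}\ge0$, the matrix Harnack inequality [H93a] holds for all vectors $Y,Z$:
$$\begin{aligned}\mathcal H(Z,Y):={}&(\partial_t\mathrm{Ric})(Y,Y)+|\mathrm{Ric}(Y)|^2-\tfrac12\nabla^2R(Y,Y)\\&+2(\nabla_Z\mathrm{Ric})(Y,Y)-2(\nabla_Y\mathrm{Ric})(Y,Z)+\mathrm{Rm}(Y,Z,Z,Y)\ \ge0.\end{aligned}\tag{2.2}$$
Here $\mathrm{Rm}(Y,Z,Z,Y)$ is the unnormalized sectional curvature.

**Lemma 2.1.** *For every $v>0$ there is $A=A(n,v)$ with the following property. Let $g(t)$, $t\in[t_0,t_1]$, be a possibly incomplete Ricci flow with $\mathrm{Rm}\ge0$. Suppose that each ball $B_t(p,r)$ is relatively compact with volume at least $vr^n$, and that $R(\cdot,t_0)\le r^{-2}$ on $B_{t_0}(p,r)$. Then $R(p,t_1)\le Ar^{-2}$.*

*Proof.* Under these curvature and volume hypotheses, Perelman's estimate [P, Corollary 11.6(a)], [KL, §45] gives
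$$R\le A'(n,v)\big(r^{-2}+(t-t_0)^{-1}\big)\quad\text{on }B_t(p,r/4).$$
This suffices if $t_1-t_0\ge r^2$. Otherwise $R\le2A'/(t-t_0)$ on these balls.

Chen's theorem [C, Theorem 3.1] states the following. If $|\mathrm{Rm}|\le k/(t-t_0)$ on relatively compact balls $B_t(p,r')$, with $k\ge1$, and initially $|\mathrm{Rm}|\le r'^{-2}$ on $B_{t_0}(p,r')$, then $|\mathrm{Rm}|(p,t)\le e^{c_nk}r'^{-2}$. Apply it with $r'$ a small dimensional multiple of $r$. ∎

## 3. The initial metrics

In §§3–5 we assume that $T<\infty$, that the $P_t$ are bounded, that (A2) holds, and that (A1) holds with $1/50$ in place of $1/100$. **All constants depend only on $n,\Lambda,\Gamma$.** In particular, they do not depend on the initial time $t_0$.

Condition (A1) gives $\sum_j(1+b_j)^{-1}<\infty$. Hence $L$ is locally a finite maximum, and the series below can be differentiated termwise.

### Smoothing the polyhedron

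Define a smooth function $\phi\ge L$ on $\mathbb R^m$ by
$$\sum_j\frac1{\phi+40-l_j}=\frac1{40}.$$
The left side is strictly decreasing in $\phi$. It is at least $1/40$ at $\phi=L$, and at most $1/50$ at $\phi=L+\Lambda$.

Let $\nabla_0$ denote the Euclidean derivative, and put $r_j=\phi+40-l_j\ge40$. Differentiating gives
$$\sum_j r_j^{-2}(\nabla_0\phi-2\nu_j)=0,\qquad\Big(\sum_j r_j^{-2}\Big)\nabla_0^2\phi=2\sum_j r_j^{-3}(\nabla_0\phi-2\nu_j)^{\otimes2}.$$
Therefore
$$L\le\phi\le L+\Lambda,\qquad|\nabla_0\phi|\le2,\qquad\nabla_0^2\phi\ge0,\qquad\operatorname{tr}\nabla_0^2\phi\le1.\tag{3.1}$$

Let $a\ge0$ and $t+(a+\Lambda)/4<T$. Applying (A2) at this later time shows that for every $x$ there is $y$ with
$$\phi(y)+4t\le-a,\qquad|x-y|\le\Gamma\,(\phi(x)+4t+a+\Lambda)_+.\tag{3.2}$$
We use (3.2) only for finitely many values of $a$, each depending only on $n,\Lambda,\Gamma$. Fix $C_1$ so that all these uses are valid for $t\le T-C_1$. All times in §§3–5 are at most $T-C_1$.

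### A convex hypersurface

Fix $t_0<T-C_1$ and put $z_0=\phi+4t_0$. Let
$$M=\{(x,\omega)\in\mathbb R^m\times S^2:\ \omega_3=e^{z_0(x)/2}\},$$
with the induced metric $g(t_0)$. Forgetting $\omega_3$ identifies $M$ with the smooth boundary of the convex body $\{\omega_1^2+\omega_2^2+e^{z_0(x)}\le1\}$. So $M\cong S^n$.

The group $O(2)$ acts on $(\omega_1,\omega_2)$. Its fixed set $F=\{\omega_3=1\}$ has codimension two. The complement is $\{z_0<0\}\times S^1$, with coordinates $(x,\theta)$. Define $\alpha\in[0,\pi/2)$ by $\cos\alpha=e^{z_0/2}$. Then
$$g(t_0)=dx^2+d\alpha^2+\sin^2\!\alpha\,d\theta^2.$$
Since $|\nabla_0\alpha|\le\cot\alpha$, we have
$$|\nabla\alpha|^2=\frac{|\nabla_0\alpha|^2}{1+|\nabla_0\alpha|^2}\le\cos^2\alpha.\tag{3.3}$$

Along a straight segment in $\{z_0\le0\}$ the function $z_0$ is convex, so $\alpha$ has total variation at most $\pi$. The lift of the segment at fixed $\theta$ is therefore longer than the segment by at most $\pi$. In particular,
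$$d_{t_0}((x,\theta),(x',\theta'))\le|x-x'|+2\pi.\tag{3.4}$$

The defining function $\Phi=e^{z_0/2}-\omega_3$ satisfies, along $M$,
$$\nabla^2\Phi=e^{z_0/2}\big(\tfrac12\nabla_0^2\phi+\tfrac14d\phi^2+g_{S^2}\big),\qquad|\nabla\Phi|^2=\tfrac14e^{z_0}|\nabla_0\phi|^2+1-e^{z_0}.$$
We have $|\nabla\Phi|\ge1/C$. This is clear where $z_0\le-1$. Where $-1\le z_0\le0$, convexity and (3.2) with $a=2$ give $|\nabla_0\phi|\ge1/(\Gamma(2+\Lambda))$.

Thus the second fundamental form satisfies $0\le\mathrm{II}\le Ce^{z_0/2}$. Let $H$ be its trace. The Gauss equation gives $\mathrm{Rm}\ge0$ and $R=2|\nabla\alpha|^2+H^2-|\mathrm{II}|^2$. Hence, for some $C_0\ge1$,
$$R\le C_0e^{z_0},\qquad H^2\le C_0e^{z_0}\qquad\text{at time }t_0.\tag{3.5}$$

### The flow

Let $g(t)$ be the Ricci flow starting at $g(t_0)$, for as long as it exists. It has $\mathrm{Rm}\ge0$ and is $O(2)$-invariant. The reflections in $O(2)$ force the form
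$$g=h+\psi^2d\theta^2\quad\text{on }M\setminus F.$$
Here $\psi=|\xi|<1$, where $\xi=\partial_\theta$. The function $|\nabla\psi|^2=\frac12|\nabla\xi|^2$ is smooth and invariant on $M$, and equals $1$ on $F$.

For a unit vector $e\perp\xi$, the plane spanned by $e$ and $\xi$ has curvature $-\nabla^2\psi(e,e)/\psi$. So $\psi$ is concave along geodesics in $M\setminus F$ orthogonal to $\xi$. Also,
$$\partial_t\log\psi=\frac{\Delta_h\psi}{\psi}=\Delta\log\psi.\tag{3.6}$$

Let $X=(X^1,\dots,X^m)$ solve $\Box X=0$ with $X_{t_0}=x$. It is $O(2)$-invariant. Applying (2.1) and the maximum principle to each $\langle X,e\rangle$ gives
$$0\le G\le I,\qquad G^{ab}:=\langle\nabla X^a,\nabla X^b\rangle.$$
So $X_t$ is $1$-Lipschitz. Finally, set
$$u=\log(1-\psi^2),\qquad z=\phi(X)+4t,\qquad\zeta=L(X)+4t.$$
At time $t_0$ we have $u=z=z_0$. By (3.1), we have $\zeta\le z\le\zeta+\Lambda$ and
$$|\nabla z|\le2,\qquad\Box z\ge3,\qquad\Box e^{z/2}\ge\tfrac12e^{z/2}.\tag{3.7}$$

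## 4. Preserved inequalities

The first inequality is an equality on the cigar.

**Lemma 4.1.** $q:=|\nabla\psi|/(1-\psi^2)\le1$.

*Proof.* This holds initially by (3.3). Put $Q=|\nabla\log\psi|$ and $W=\psi^{-1}-\psi>0$. We must show that $Q\le W$.

The Hessian of $\log\psi$ has the eigenvalue $Q^2$ in the direction of $\xi$. Where $Q>0$, its restriction to $\xi^\perp$ has norm at least $|\nabla Q|$. So (2.1) and (3.6) give $\Box Q\le-Q^3$ there. Also $\Box W=-WQ^2$ by (3.6). Hence
$$\Box(Q-W)\le-Q^2(Q-W)\quad\text{where }Q>0.$$
Near $F$ we have $|\nabla\psi|=1+O(\psi^2)$, so $Q-W$ extends continuously by zero to $F$. It therefore cannot have a positive space-time maximum. ∎

By (3.6), the smooth function $u\le0$ satisfies
$$\Box u=4q^2,\qquad|\nabla u|^2=4(1-e^u)q^2\le4.\tag{4.1}$$

The next lemma shows that the corners of the polyhedron cause only a bounded error, however long the flow runs.

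**Lemma 4.2.** $u\le\zeta+\Lambda$.

*Proof.* Fix $\delta>0$ and define
$$\ell_j=l_j(X)+4t+\delta(1+t-t_0),\qquad a=e^{u/2}\in(0,1],$$
$$\tau=40+2a,\qquad r_j=u+\tau-\ell_j.$$
Then $\Box\ell_j=4+\delta$ and $|\nabla\ell_j|\le2$. By (4.1),
$$\nabla\tau=a\nabla u,\qquad\Box\tau=a\Box u-\tfrac a2|\nabla u|^2\ge2aq^2.$$

We claim that the continuous function $\Theta=\sum_j\tau/(r_j)_+$, with values in $(0,\infty]$, stays larger than $1$. This holds at $t_0$, by the definition of $\phi$ and because $\tau\ge40$ and $\delta>0$.

Suppose that $\Theta=1$ at some point for the first time. There all $r_j\ge\tau$. So $\Psi=\sum_jr_j^{-1}-\tau^{-1}$ is smooth nearby, and at that point $\Psi=0$, $\nabla\Psi=0$ and $\Box\Psi\le0$.

Put $\sigma_j=\tau/r_j$ and $S=\sum_j\sigma_j^2\in(0,1]$. The first two conditions say
$$\sum_j\sigma_j=1,\qquad\sum_j\sigma_j^2\nabla r_j=\nabla\tau=a\nabla u.\tag{4.2}$$
Since $\Box r_j=4q^2+\Box\tau-4-\delta$, direct differentiation gives
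$$\tau^2\Box\Psi=\delta S+4S(1-q^2)+(1-S)\Box\tau-\frac2\tau\mathcal V,\tag{4.3}$$
where $\mathcal V=\sum_j\sigma_j^3|\nabla r_j|^2-|\nabla\tau|^2$.

By (4.2), $\mathcal V$ is the variance of the vectors $w_j=\sigma_j\nabla r_j$ with respect to the weights $\sigma_j$. Since $\sigma_j(1-\sigma_j)\le\sum_i\sigma_i(1-\sigma_i)=1-S$,
$$\mathcal V=\sum_{i<j}\sigma_i\sigma_j|w_i-w_j|^2\le2\sum_j\sigma_j(1-\sigma_j)|w_j|^2\le2(1-S)\sum_j|w_j|^2.$$

Now square $\nabla\ell_j=(1+a)\nabla u-\nabla r_j$, multiply by $\sigma_j^2$, and sum. Using (4.2) and then (4.1), we get
$$\begin{aligned}\sum_j|w_j|^2&\le4S-S(1+a)^2|\nabla u|^2+2a(1+a)|\nabla u|^2\\&\le S(4-|\nabla u|^2)+16aq^2\\&\le4S(1-q^2)+20aq^2.\end{aligned}$$
As $\tau\ge40$ and $q\le1$, it follows that
$$\frac2\tau\mathcal V\le\frac25S(1-q^2)+2(1-S)aq^2.$$
Then (4.3) gives $\tau^2\Box\Psi\ge\delta S>0$. This contradiction proves the claim.

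If $u>\sup_j\ell_j+\Lambda$ somewhere, then (A1) gives $\Theta\le42/50$ there, which is impossible. Letting $\delta\to0$ proves the lemma. ∎

For $V\in\mathbb R^m$, put $f_V=\langle X,V\rangle$ and
$$\mathcal E_V=|V|^2-|\nabla f_V|^2+R-2\Delta f_V.$$

**Lemma 4.3.** *For every $V$ we have $\mathcal E_V\ge-C_0e^{-(t-t_0)/2}e^{z/2}$. Consequently,*
$$|\partial_tX|^2=|\Delta X|^2\le R+C_0e^{z/2}.\tag{4.4}$$

*Proof.* By (2.1), $\Box\mathcal E_V=2|\mathrm{Ric}-\nabla^2f_V|^2\ge0$. Let $\mathbf n$ be the outer unit normal of the initial hypersurface. At time $t_0$,
$$\mathcal E_V=\langle V,\mathbf n\rangle^2+R+2H\langle V,\mathbf n\rangle\ge-H^2\ge-C_0e^{z_0/2}.$$
The first assertion follows from (3.7) and the maximum principle. For (4.4) at $(p,t)$, take the constant vector $V=\Delta X(p,t)$. ∎

## 5. Estimates independent of the initial time

### The interior stays almost flat

For a constant $D$ to be chosen, put
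$$\Omega_t=\{z(\cdot,t)\le-D\},\qquad\varepsilon=e^{(z+D)/4}.$$

**Lemma 5.1.** *One can choose $D$ so that*
$$R\le\varepsilon^2/8\quad\text{on }\Omega_t.\tag{5.1}$$
*Moreover, at every $p=(x,\theta)\in\Omega_t$ and for $t_0\le s\le t$,*
$$z(p,s)\le z(p,t)-3(t-s),\qquad|X_t(p)-x|\le\varepsilon,\qquad e^{-1}g(t_0)\le g(t)\le g(t_0).\tag{5.2}$$
*Finally,*
$$\phi(x)+4t\le-D-3\quad\Longrightarrow\quad(x,\theta)\in\Omega_t.\tag{5.3}$$

*Proof.* Take $D>\Lambda$ with $C_0e^{-D/2}<1/8$. Then (5.1) holds strictly at $t_0$. Lemma 4.2 gives $z\ge-\Lambda$ on $F$, so
$$d_t(\Omega_t,F)\ge(D-\Lambda)/2.\tag{5.4}$$

*Step 1: (5.1) on $[t_0,t_1]$ implies (5.2) and (5.3) there.* By (4.4), $|\partial_tX|\le\varepsilon/2$ on $\Omega_t$. Hence $\partial_tz\ge3$ on $\Omega_t$. So a point of $\Omega_t$ lies in every earlier $\Omega_s$, and the first inequality of (5.2) holds. Integrating in time,
$$\int_{t_0}^t|\partial_sX|\,ds\le\tfrac23\varepsilon,\qquad\int_{t_0}^tR\,ds\le\tfrac1{12}\varepsilon^2.$$
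This gives the rest of (5.2).

A point as in (5.3) lies in $\Omega_{t_0}$. As long as it remains in $\Omega_s$, with $s\le t$, it has $z\le\phi(x)+2+4s\le-D-1$. So it cannot leave by time $t$.

*Step 2: a first failure of (5.1) must occur on $\{z=-D\}$.* Let $t_1>t_0$ be the first time at which $R\ge\varepsilon^2/8$ at some $p_1=(x_1,\theta_1)\in\Omega_{t_1}$.

Since $\Box z>0$, every point of $\Omega_{t_1}\times\{t_1\}$ is a limit of points at earlier times with $z<-D$. So (5.1) holds on $[t_0,t_1]$, with equality at $(p_1,t_1)$. If $z(p_1,t_1)<-D$, then at that point (3.7) gives
$$0\le\Box(R-\varepsilon^2/8)\le2R^2-\tfrac12R<0.$$
Hence $z(p_1,t_1)=-D$ and $R(p_1,t_1)=1/8$.

*Step 3: this is impossible for large $D$.* Let $\rho\ge5+\Lambda$ and $r=8\Gamma\rho$. Lift the flow to the cover $\{z_0<0\}\times\mathbb R$ of $M\setminus F$, and let $\tilde p_1$ be a lift of $p_1$.

We have $\phi(x_1)+4t_1\le-D+2$. So (3.2) with $a=D+3+2\rho$ gives a point $y$ with $|y-x_1|\le3\Gamma\rho$ such that $\phi+4t_1\le-D-3$ on the Euclidean ball $B(y,\rho)$. By (5.3), the set
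$$E=B(y,\rho)\times[\theta_1-\rho,\theta_1+\rho]$$
lies over $\Omega_t$ for all $t\in[t_0,t_1]$.

On the convex set $\{z_0\le-1\}$ we have $d\alpha^2\le dx^2$. Thus $E\subset B_{t_0}(\tilde p_1,r)\subset B_t(\tilde p_1,r)$. By (5.2), $g(t)\ge\frac15(dx^2+d\theta^2)$ on $E$. Therefore
$$\operatorname{vol}B_t(\tilde p_1,r)\ge vr^n\qquad(t_0\le t\le t_1),$$
where $v=v(n,\Gamma)>0$ does not depend on $\rho$ or $D$.

First fix $\rho$ so that $A(n,v)r^{-2}<1/8$. Then take $D$ so large that also $D>\Lambda+2r$ and $C_0e^{-D+2r}\le r^{-2}$. The balls are relatively compact by (5.4), and initially $R\le r^{-2}$ on them by (3.5). Lemma 2.1 gives $R(p_1,t_1)<1/8$, a contradiction. ∎

### The caps move at full speed

Write $d_F(p,t)=d_t(p,F)$.

**Lemma 5.2.** *On $\Omega_t$ we have $d_F\le C-z/2$ and $u\ge z-C$.*

*Proof.* Let $\gamma(s)$ be a unit-speed shortest geodesic from $F$ to $p$. It is orthogonal to $\xi$, because $\langle\gamma',\xi\rangle$ is constant. Along it, $\psi'(0)=1$ and $\psi''\le0$. Lemma 4.1 gives $\psi\le\sqrt{1-\psi'}$. Hence
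$$\int_\gamma\mathrm{Ric}(\gamma',\gamma')\ge\int_\gamma\frac{-\psi''}{\psi}\ge\int_\gamma\frac{(1-\psi')'}{\sqrt{1-\psi'}}=2\sqrt{1-\psi'(d_F)}\ge2\psi(p,t).$$
So $\partial_td_F\le-2\psi$ in the sense of upper forward difference quotients.

Let $p=(x,\theta)\in\Omega_t$. By Lemma 4.2 and (5.2),
$$\int_{t_0}^t(1-\psi(p,s))\,ds\le\int_{t_0}^te^{z(p,s)+\Lambda}\,ds\le C.$$
Thus $d_F(p,t)\le d_F(p,t_0)-2(t-t_0)+C$.

Choose $j$ with $l_j(x)=L(x)$. The ray from $x$ in the direction $\nu_j$ reaches $\{z_0=0\}$ within distance $-\frac12(L(x)+4t_0)$. Lifting it gives $d_F(p,t_0)\le-\frac12(L(x)+4t_0)+\pi$. Combining these estimates,
$$d_F(p,t)\le-\tfrac12(L(x)+4t)+C\le-\tfrac12z(p,t)+C.$$
Finally, $u=0$ on $F$ and $|\nabla u|\le2$, so $u\ge-2d_F$. ∎

**Lemma 5.3.** *Every point of $(M,g(t))$ lies within distance $C$ of $\Omega_t$.*

*Proof.* The set $\Omega_t$ is nonempty by (3.2) and (5.3). By Lemma 5.2, there is $c>0$ with $\psi\le1-2c$ on $\{z=-D\}$.

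It suffices to consider $p'\notin\Omega_t\cup F$. Let $p$ be a nearest point of $\Omega_t$. Use (3.2) with a large constant $a$, together with (3.4), (5.2), (5.3) and Lemma 4.2. This gives $o\in\Omega_t$ with $d_t(o,p)\le C$ and $\psi(o)\ge1-c$.

Let $\gamma$ be a shortest geodesic from the orbit of $o$ to $p'$. It is orthogonal to $\xi$. It avoids $F$, since otherwise rotating its initial part would produce a minimizer with a corner. So $\psi$ is concave along $\gamma$.

The length of $\gamma$ is at most $C+d_t(p,p')$. It meets $\{z=-D\}$ at some point $p''$, and the part after $p''$ has length at least $d_t(p,p')$. So the part before $p''$ has length at most $C$, and $\psi$ drops by at least $c$ along it.

By concavity, $\psi'\le-c/C$ after $p''$. Since $0\le\psi\le1$, we obtain $d_t(p,p')\le C/c$. ∎

**Proposition 5.4.** *The flow exists on $[t_0,T-C_1]$ and satisfies conclusion 1 of Theorem 1.1. Moreover, everywhere,*
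$$\zeta\le C,\qquad|u-\zeta|\le C,\qquad d_F\le C-\zeta/2,\qquad\operatorname{vol}B_t(p,1)\ge1/C,\tag{5.5}$$
$$R\le Ce^{\zeta/2},\qquad|\Delta X|\le Ce^{\zeta/4},\qquad|\nabla^2X|\le C,\qquad0\le I-G\le Ce^{\zeta/8}I,\tag{5.6}$$
$$\mathcal E_V\ge-Ce^{-(t-t_0)/2}.\tag{5.7}$$

*Proof.* The functions $z,u,d_F$ are $2$-Lipschitz. So Lemmas 4.2, 5.2 and 5.3 give the first three estimates in (5.5). Lemma 4.3 then gives (5.7).

*Distances.* For $p,p'\in\Omega_t$, (3.4) and (5.2) give $d_t(p,p')\le|X_t(p)-X_t(p')|+2\pi+2$. Lemma 5.3 extends this to $M$ with a larger constant.

By (A2) and $\zeta\le C$, the image $X_t(M)$ lies within distance $C$ of $P_t$. By (3.2), (5.2) and (5.3), every point of $P_t$ lies within distance $C$ of $X_t(\Omega_t)$. This proves conclusion 1.

*Volume and curvature.* By Lemma 5.3, (3.2) and (5.3), every point lies within distance $C$ of a set $B(y,1)\times S^1\subset\Omega_t$. This set has diameter at most $C$ and, by (5.2), volume at least $1/C$. The Bishop–Gromov inequality gives $\operatorname{vol}B_t(p,r)\ge r^n/C$ for $r\le1$.

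Lemma 2.1 with $r=C_0^{-1/2}$ now gives $R\le C$. So the flow exists up to time $T-C_1$. Together with (5.1) and (4.4), this proves the first two estimates in (5.6).

*Derivatives of $X$.* Let $e$ be a unit vector. By (2.1), $|\nabla^2f_e|^2+C|\nabla f_e|^2$ is a subsolution of the heat equation for large $C$. It is initially bounded because $\mathrm{II}$ is. So $|\nabla^2X|\le C$.

For the last estimate we may assume that $z(p,t)\le-D-10$. Write $p=(x,\theta)$, and put $s=e^{z(p,t)/8}$ and $p'=(x+se,\theta)$. By (5.2) and (5.3), $p'\in\Omega_t$, and $|X_t-X_{t_0}|\le Cs^2$ at both points. The formula for $g(t_0)$ gives $d_t(p,p')\le d_{t_0}(p,p')\le s+Cs^2$. Taylor's formula yields
$$s-Cs^2\le f_e(p',t)-f_e(p,t)\le s|\nabla f_e|(p,t)+Cs^2.$$
Hence $|\nabla f_e|\ge1-Cs$, as required. ∎

## 6. The ancient limit

We now prove conclusions 1 and 2 of Theorem 1.1. Fix any configuration admissible up to time $T$.

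### Bounded approximations

Choose finite times $T_i<T$ increasing to $T$, and points $x_i\in P_{T_i}$. Add to the $l_j$ the $2m$ functions
$$2(\pm\langle x-x_i,e_a\rangle-\beta_i),\qquad1\le a\le m,$$
and let $L_i$ be the new supremum. Take $\beta_i>2|T_i|+|x_i|$ so large that $L_i=L$ on $B(0,i)$. For $t<T_i$, the new polyhedron is the intersection of $P_t$ with a cube centered at $x_i\in P_t$.

Condition (A1) holds with constant $\Lambda+200m$ and right side $1/50$.

To check (A2) for $t<T_i$, let $\delta=(L_i(x)+4t)_+$. Move $x$ a distance at most $\Gamma\delta$ into $P_t$. Then move toward $x_i$ until the cube is reached. The second move stays in $P_t$ and has length at most $\sqrt m(\Gamma+1)\delta$. So (A2) holds with constant $3\sqrt m\,\Gamma$.

### Convergence

Apply Proposition 5.4 to these configurations with $t_0=-i$. Its constants are independent of $i$. At one fixed time, choose base points whose images under $X$ stay bounded. By Hamilton's compactness theorem, a subsequence converges to a complete ancient flow $(M,g(t))_{t<T-C}$ with $\mathrm{Rm}\ge0$ and $R\le C$.

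The maps $X$ are uniformly Lipschitz in space and time and solve the heat equation, so they subconverge smoothly. The $O(2)$-orbits have diameter at most $\pi$, so the isometric actions subconverge too.

The estimates (5.5), (5.6) and conclusion 1 pass to the limit. For the density of $X_t(M)$ in $P_t$, note that points with bounded $X$ stay at bounded distance from the base points. By (5.7),
$$\mathcal E_V\ge0\quad\text{for every }V.\tag{6.1}$$

The bound on $d_F$ shows that the limit Killing field $\xi$ has a zero at which $\nabla\xi$ has rank two. Also, some element of $O(2)$ fixes the base point and acts on its tangent space as a hyperplane reflection.

If the $P_t$ are bounded, then $M$ is compact and hence diffeomorphic to $S^n$. Otherwise $M$ is noncompact.

### Strict positivity

Assume that the $\nu_j$ span $\mathbb R^m$. Then $L$ is unbounded above on every line. Since $L(0)\le0$, conclusion 1 gives
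$$\inf_M\zeta(\cdot,t)\le4t+C\quad\text{for }t\ll0.\tag{6.2}$$
We work at sufficiently negative times on the universal cover, with its de Rham splitting.

*There is no Euclidean factor.* Suppose that $e$ is a parallel unit field on such a factor. Each component $v$ of $dX(e)$ is a bounded ancient solution of the heat equation with bounded gradient. Apply the maximum principle to $2(t-s)|\nabla v|^2+v^2$ and let $s\to-\infty$. This shows that $dX(e)$ is constant.

So $X$ is affine along the lines in the direction $e$, and $\zeta\le C$ forces $dX(e)=0$. Where $\zeta\ll0$, (5.5) and (5.6) show that $\xi\ne0$ and $\ker dX=\mathbb R\xi$. Hence $\langle e,\xi\rangle\ne0$ there.

But $\langle e,\xi\rangle$ has zero Hessian, because $\xi$ is Killing and $e$ is parallel. It is bounded, hence constant, and it vanishes at a zero of $\xi$. This is a contradiction.

*There is only one factor.* The field $\xi$ is a sum of Killing fields of the factors. Since $\nabla\xi$ has rank two at a zero of $\xi$, exactly one summand is nonzero. So $u$ is a function on that factor alone.

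By (5.5) and (5.6), $R\le Ce^{u/2}$. By (6.2), any other factor therefore has $\sup R\le Ce^{2t}$. However, $\Box R\le2R^2$ implies that every nonflat ancient flow with bounded nonnegative curvature operator has $\sup R\ge c/|t|$ for $t\ll0$. So there is no other factor.

*The holonomy is $SO(n)$.* Otherwise, by Berger's classification [Be, Chapter 10], either the metrics are Einstein or the holonomy is $U(n/2)$.

In the first case $\sup R=\inf R\le Ce^{2t}$, which was just excluded. In the second case the parallel complex structure $J$ is unique up to sign. Our hyperplane reflection must then commute or anticommute with $J$. Both are impossible, since its eigenspaces have dimensions $1$ and $n-1>1$.

Thus $\mathrm{Rm}>0$ at very negative times, and hence at all times. If $M$ is noncompact, it is diffeomorphic to $\mathbb R^n$, as is every complete noncompact manifold of positive sectional curvature [GM]. This proves conclusions 1 and 2.

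## 7. Translating polyhedra give solitons

We prove conclusion 3. Assume that $T=\infty$ and $\langle\nu_j,V\rangle=-2$ for all $j$. Then
$$L(x+sV)=L(x)-4s.\tag{7.1}$$
Write $f=f_V$ and $\mathcal E=\mathcal E_V\ge0$. Constants may now depend on $V$. We prove the soliton equation at time $0$; the argument is the same at any other time.

For a curve $\gamma:[t_1,t_2]\to M$, define
$$\mathcal A(\gamma)=\int_{t_1}^{t_2}\big(\mathcal E+|\gamma'-\nabla f|^2\big)\,dt\ \ge0,$$
where all quantities are evaluated at $(\gamma(t),t)$. Since $\partial_tf=\Delta f$,
$$\mathcal A(\gamma)=\int_{t_1}^{t_2}\big(R+|\gamma'|^2+|V|^2\big)\,dt-2\big[f(\gamma(t),t)\big]_{t_1}^{t_2}.\tag{7.2}$$

For $S>0$, let $\beta_S^+(p)$ be the infimum of $\mathcal A$ over curves on $[0,S]$ with $\gamma(0)=p$ and the other endpoint free. Define $\beta_S^-(p)$ in the same way using $[-S,0]$.

These functions are nonnegative and nondecreasing in $S$. The flow is complete, and its curvature, $\mathcal E$ and $|\nabla f|$ are bounded. So the direct method shows that the infima are attained by smooth curves and are continuous in $p$.

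### Step 1: a Hessian bound

We claim that, in the sense of upper support functions along geodesics,
$$\nabla^2\beta_S^\pm\le\mp2(\mathrm{Ric}-\nabla^2f)+\frac2Sg.\tag{7.3}$$

Let $Z=\gamma'$, and consider a variation $\gamma_s(t)=\exp^{g(t)}_{\gamma(t)}(sY(t))$. Under Ricci flow the connection satisfies
$$\langle(\partial_t\nabla)_YY,Z\rangle=(\nabla_Z\mathrm{Ric})(Y,Y)-2(\nabla_Y\mathrm{Ric})(Y,Z).$$
So the second derivative at $s=0$ of $\int(R+|\gamma_s'|^2)\,dt$ is
$$\int\Big(\nabla^2R(Y,Y)+2|\nabla_ZY|^2-2\mathrm{Rm}(Y,Z,Z,Y)+4(\nabla_Y\mathrm{Ric})(Y,Z)-2(\nabla_Z\mathrm{Ric})(Y,Y)\Big)dt.$$
Put $\dot Y=\nabla_ZY-\mathrm{Ric}(Y)$. Then
$$\frac d{dt}\mathrm{Ric}(Y,Y)=(\partial_t\mathrm{Ric}+\nabla_Z\mathrm{Ric})(Y,Y)+2|\mathrm{Ric}(Y)|^2+2\,\mathrm{Ric}(Y,\dot Y).$$
Substituting, the second derivative equals
$$\big[2\,\mathrm{Ric}(Y,Y)\big]_{t_1}^{t_2}+2\int\big(|\dot Y|^2-\mathcal H(Z,Y)\big)\,dt.$$

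Now let $\gamma$ be a minimizer for $\beta_S^\pm(p)$. Given a unit vector $e$ at $p$, solve $\nabla_ZE=\mathrm{Ric}(E)$ with $E(0)=e$. Then $|E|\equiv1$. Take $Y=(1-|t|/S)E$. It vanishes at the free endpoint, and $\int|\dot Y|^2dt=1/S$. The Harnack inequality (2.2) and (7.2) give (7.3).

### Step 2: the action is small far inside

Put $\kappa=e^{\zeta/16}$. We claim that if $\kappa(p,0)$ is small enough, then
$$\beta_S^\pm(p)\le C\kappa(p,0)\quad\text{for all }S.\tag{7.4}$$

For $\pm t\ge0$, solve
$$\gamma'=(1\pm\kappa)\nabla f,\qquad\gamma(0)=p.$$
The vector field is bounded and locally Lipschitz, so the solution exists for all such $t$. By (5.6),
$$\frac d{dt}X(\gamma(t),t)=\Delta X+(1\pm\kappa)GV=(1\pm\kappa)V+O(\kappa^2).$$
By (7.1), $\frac d{dt}\zeta=\mp4\kappa+O(\kappa^2)$ almost everywhere along $\gamma$. So if $\kappa(p,0)$ is small, then $\zeta$ decreases at rate at least $3\kappa$ as $|t|$ increases. Hence $\int\kappa^2\,d|t|\le\frac{16}3\kappa(p,0)$.

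By (5.6), the integrand of $\mathcal A(\gamma)$ is at most $C\kappa^2$. This proves (7.4).

### Step 3: conclusion

The sum $\beta_S=\beta_S^++\beta_S^-$ is nonnegative, and $\nabla^2\beta_S\le(4/S)g$ by (7.3).

Given $p'\in M$ and a point $p$ as in Step 2, extend a shortest geodesic from $p'$ to $p$ by the same length beyond $p$. Semiconcavity along this geodesic, and nonnegativity at its far end, give
$$\beta_S(p')\le2\beta_S(p)+\frac4Sd_0(p,p')^2.$$
Let $S\to\infty$. By monotonicity in $S$, we obtain $\sup_S\beta_S(p')\le C\kappa(p,0)$.

By (7.1) and conclusion 1, $\kappa(p,0)$ can be made arbitrarily small. Hence $\beta_S^\pm\equiv0$ for all $S$. The two inequalities (7.3) now read
$$-g/S\le\mathrm{Ric}-\nabla^2f\le g/S.$$
Letting $S\to\infty$ gives $\mathrm{Ric}=\nabla^2f$. This completes the proof of Theorem 1.1. ∎

## 8. Proofs of Theorems A–D

**Lemma 8.1.**

1. *Every finite configuration satisfies (A1). For every infinite sequence of unit vectors $\nu_j$, one can choose $b_j\ge0$ so that (A1) holds.*
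2. *If some $V$ satisfies $\langle\nu_j,V\rangle\le-2$ for all $j$, then (A2) holds with $T=\infty$.*
3. *If $\bigcap_j\{\langle x,\nu_j\rangle\le2\}$ is bounded, then the $P_t$ are bounded and (A2) holds with $T=-1$.*

*Proof.* (1) The finite case is clear. In the infinite case, call a finite index set $I$ a *circuit* if $(\nu_j)_{j\in I}$ is a minimal affinely dependent family. For each circuit fix nonzero coefficients $c_j$ with
$$\sum_Ic_j=0,\qquad\sum_Ic_j\nu_j=0,\qquad\sum_I|c_j|=1.$$
Choose $b_k$ inductively so large that $|\sum_Ic_jb_j|\ge2^k$ for each of the finitely many circuits with $\max I=k$.

For every $x$ we have $\sum_Ic_j(L-l_j)(x)=2\sum_Ic_jb_j$. So each such circuit contains an index $j$ with $(L-l_j)(x)\ge2^k$.

Consequently the set $\{j\ge i:(L-l_j)(x)<2^i\}$ contains no circuit, and has at most $m+1$ elements. Thus at most $i+m+1$ indices satisfy $(L-l_j)(x)<2^i$. The sum in (A1) is therefore at most
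$$\sum_{i\ge0}\frac{i+m+1}{\Lambda+2^{i-1}-1},$$
which tends to $0$ as $\Lambda\to\infty$.

(2) This follows from $L(x+sV)\le L(x)-4s$ for $s\ge0$.

(3) Every unit vector has positive inner product with some $\nu_j$. By compactness, $L(x)\ge c|x|-C$ with $c>0$. Also $L(0)\le0$.

Let $t<-1$ and $x\notin P_t$. By convexity, $y=4|t|x/L(x)$ lies in $P_t$. Moreover
$$|x-y|=\frac{|x|}{L(x)}(L(x)+4t),$$
and $|x|/L(x)$ is bounded on $\{L\ge4\}$. ∎

**Proof of Theorems A and B.** Given $N$ and $V$ as in Theorem B, choose a finite or countable dense family $(\nu_j)$ in $N$, and choose $b_j$ by Lemma 8.1. The configuration is admissible up to time $\infty$.

Theorem 1.1 gives a steady gradient soliton $(\mathbb R^n,g(0),f)$ with $\mathrm{Rm}>0$ and $f=\langle X_0,V\rangle$. As $\lambda\downarrow0$, the sets $\lambda P_0$ decrease to $K_N$. By conclusion 1, $K_N$ is the asymptotic cone.

Now let $n\ge4$, so that $m\ge3$. Let $N'$ be any finite subset of the cap
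$$\{\eta\in S^{m-2}:\eta_1\ge\tfrac12\}$$
that affinely spans $\mathbb R^{m-1}$. Such subsets exist because $m\ge3$. Put
$$N=\{(\eta,-1)/\sqrt2:\eta\in N'\},\qquad V=2\sqrt2\,e_m,\qquad w=-2e_1-e_m.$$
Then $N$ spans $\mathbb R^m$. For $\nu=(\eta,-1)/\sqrt2\in N$,
$$\langle\nu,V\rangle=-2,\qquad\langle w,\nu\rangle=\frac{1-2\eta_1}{\sqrt2}\le0,\qquad\text{while}\quad\langle w,V\rangle<0.$$
So the ray $\{sw:s\ge0\}$ lies in $P_0$. By conclusion 1, there are points $p_s$ with $|X_0(p_s)-sw|\le C$. Hence $f(p_s)\to-\infty$ as $s\to\infty$.

The function $f$ is convex, so a critical point would be a global minimum. Thus $f$ has no critical point. Any other potential differs from $f$ by a function with parallel gradient, hence by a constant. Since $\mathrm{Ric}>0$, the field $\nabla R=-2\,\mathrm{Ric}(\nabla f)$ never vanishes either. This proves Theorem A.

Finally, let $N'$ have $k$ elements. The vectors in $N$ are exactly the facet normals of $K_N$, because $V+2\nu$ lies in $K_N$ and on only the hyperplane with normal $\nu$. Isometric convex cones with nonempty interior and containing no line are congruent by an element of $O(m)$. So these cones depend on at least $k(m-2)-\dim O(m)$ parameters up to isometry.

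Homothetic solitons have isometric asymptotic cones, and $k$ is arbitrary. This completes the proof of Theorem B. ∎

**Proof of Theorem C.** Take the normals $-e_m$ and $(\pm e_a-e_m)/\sqrt2$ for $1\le a<m$, with all $b_j=0$. Lemma 8.1(2) applies with $V=2\sqrt2\,e_m$. Theorem 1.1 gives an eternal flow on $\mathbb R^n$ with uniformly bounded positive curvature operator.

Write $x=(x',x_m)$. Then
$$P_0=\{x_m\ge|x'|_\infty\},\qquad P_{-1}=\{x_m\ge-2,\ x_m\ge|x'|_\infty-2\sqrt2\},$$
and $P_t=|t|P_{-1}$ for $t<0$. The set $P_0$ is a cone, while $P_{-1}$ has $2^{m-1}\ge2$ vertices.

Suppose that all time slices were isometric. By conclusion 1 and rescaling, there would be correspondences between $P_{-1}$ and $P_0$ with distortion at most $C/|t|\to0$.

Every point of the cone $P_0$ at distance at least $\delta$ from the origin is the midpoint of a segment of length $2\delta$ in $P_0$. A vertex of $P_{-1}$ is not the midpoint of any nontrivial segment in $P_{-1}$. By local compactness of $P_{-1}$, the points corresponding to any vertex must therefore tend to the origin. This is impossible for two distinct vertices. ∎

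**Proof of Theorem D.** Choose a finite or countable dense family among the normals defining $P$, and choose $b_j$ by Lemma 8.1. The normals span $\mathbb R^m$ because $P$ is bounded. After a time translation, Theorem 1.1 gives an ancient flow on $S^n$ with $\mathrm{Rm}>0$; the translation does not affect the blow-down.

As $t\to-\infty$, the compact sets
$$|t|^{-1}P_t=\bigcap_j\{x:\langle x,\nu_j\rangle\le2+b_j/|t|\}$$
decrease to $P$, and so converge to it in the Hausdorff distance. Conclusion 1 of Theorem 1.1 completes the proof. ∎
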